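\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Hn}{\mathcal H^n}
\newcommand{\G}{\mathbf G}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\Isom}{Isom}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{conjecture}[subsection]{Conjecture}
\newtheorem{question}[subsection]{Question}

\begin{document}

\title[Algebraic fibering by Hecke translates]{Algebraic fibering of closed arithmetic hyperbolic manifolds by random sums of Hecke translates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
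We prove that every closed arithmetic hyperbolic manifold of dimension $n\geq4$, other than the trialitarian $7$-manifolds, has a finite cover whose fundamental group maps onto $\Z$ with finitely generated kernel. This was known for the manifolds defined by quadratic forms, through their totally geodesic hypersurfaces, but not for those defined over quaternion algebras, which have no such hypersurfaces. Moreover, a closed congruence manifold of dimension $n\geq 4$ has a congruence cover of this kind if and only if it has one with positive first Betti number. The fibered class is a random linear combination of Hecke translates of any one nonzero class. Its harmonic primitive is locally close to a log-correlated Gaussian field, and we show that this field violates a local fibering criterion so rarely that, with high probability, no point of the cover violates it.
\end{abstract}

\maketitle
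\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since closed hyperbolic $3$-manifolds were shown to fiber virtually \cite{Agol13}, attention has moved to the following statement, recorded for instance in \cite{Kielak25}:

\begin{conjecture}\label{conj}
Every finite-volume hyperbolic manifold of odd dimension has a finite cover that is a bundle over the circle.
\end{conjecture}

Such a cover must in particular \emph{fiber algebraically}: its fundamental group must map onto $\Z$ with finitely generated kernel. This weaker property can hold in even dimensions too, and its virtual version has been open even for arithmetic manifolds.

In dimension $n\geq4$ these form three families \cite{LM}. Those of \emph{type I} come from quadratic forms. Their totally geodesic hypersurfaces make their fundamental groups virtually RFRS \cite{BHW}, so they virtually fiber algebraically by Kielak's theorem \cite{Kielak20}. Those of \emph{type II} come from skew-Hermitian forms over quaternion division algebras. They fill infinitely many commensurability classes in every odd dimension and contain no closed totally geodesic hypersurface. To our knowledge, none of dimension at least $5$ was known to virtually fiber algebraically. The remaining \emph{trialitarian} manifolds occur only when $n=7$.

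Our main result treats types I and II together. All manifolds below are orientable.

\begin{theorem}\label{main}
Let $M$ be a closed arithmetic hyperbolic manifold of dimension $n\geq4$ which is not trialitarian. Then some finite cover of $M$ fibers algebraically. If $M$ is a congruence manifold, the cover can be chosen to be one as well.
\end{theorem}

Passing to cyclic covers, we see that each such $M$ has covers of unbounded degree whose fundamental groups have bounded rank. Agol and Stover \cite{AS} took up the question of which arithmetic groups fiber on a congruence subgroup, and showed that $\mathrm{SO}(4,1;\Z)$ and many Bianchi groups do. Trialitarian congruence manifolds have $b_1=0$ \cite{BC17}, so for closed manifolds of dimension at least $4$ we get a complete answer:

\begin{corollary}
For a closed congruence hyperbolic manifold $M$ of dimension $n\geq4$, the following are equivalent: some congruence cover fibers algebraically; some congruence cover has $b_1>0$; $M$ is not trialitarian.
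\end{corollary}

The method starts from the work of Dunfield and Ramakrishnan \cite{DR}. They pull one cohomology class back along the many covering maps that define Hecke operators. The number of pullbacks exceeds every power of the logarithm of the degree, and information about the Hecke operators locates these classes relative to the fibered faces. Their initial class has to fiber. We show that the same supply of pullbacks can create a fibered class out of an arbitrary one.

Call a nonzero class in $H^1(\Lambda;\R)=\mathrm{Hom}(\Lambda,\R)$ \emph{fibered} if all rational classes close enough to it have finitely generated kernel. If $g$ commensurates $\Gamma$ and $\omega\in H^1(\Gamma;\R)$, the \emph{Hecke translate} $g^*\omega$ is the class $\gamma\mapsto\omega(g\gamma g^{-1})$ on $g^{-1}\Gamma g$. For a finite set $A$ of such elements, let $A^m$ be the list of all $|A|^m$ products of $m$ of them, repetitions included. Put
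\[
\Gamma_m=\Gamma\cap\bigcap_{g\in A^m}g^{-1}\Gamma g,
\qquad
\omega_m=\sum_{g\in A^m}\xi_g\,g^*\omega\in H^1(\Gamma_m;\R),
\]
where the $\xi_g$ are independent standard Gaussians. Theorem~\ref{main} follows from:

\begin{theorem}\label{random}
Let $n\geq4$, let $\Gamma<\Isom^+(\Hn)$ be a torsion-free cocompact congruence lattice, and let $0\neq\omega\in H^1(\Gamma;\R)$. There are a finite set $A$ and constants $C,c>0$ such that, for all large $m$, the group $\Gamma_m$ is a congruence subgroup of index at most $e^{Cm}$ and
\[
\Prob(\omega_m\text{ is fibered})\geq1-\exp(-cm^{7/6}).
\]
\end{theorem}

We recognize fibered classes by a local test. A \emph{height function} for $\chi\in H^1(\Lambda;\R)$ is a smooth $F\colon\Hn\to\R$ with $F(\gamma x)=F(x)+\chi(\gamma)$ for all $\gamma\in\Lambda$.

\begin{lemma}\label{climb}
Let $\Lambda<\Isom^+(\Hn)$ be a torsion-free cocompact lattice and $F$ a height function for $\chi$. Let $\tau>0$ and $L\geq 3R>0$. Suppose that both $f=F$ and $f=-F$ satisfy:
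\begin{enumerate}
\item For every $x$ there is $x^+\in B(x,R)$ with $f(x^+)\geq f(x)+4\tau$.
\item Any $x,y$ with $\dist(x,y)\leq3R$ are joined by a path in $B(x,L)$ on which $f\geq\min(f(x),f(y))-\tau$.
\end{enumerate}
Then $\chi$ is fibered.
\end{lemma}

\subsection{Outline of the argument}
The spectral gap of a Hecke operator shows that, on every ball of radius a small multiple of $m$, the normalized harmonic height function of $\omega_m$ is close to a universal Gaussian field $h$. In the upper half-space, $h(x,t)$ is the log-correlated field on $\R^{n-1}$ smoothed at scale $t$. As the cover has volume at most $e^{Cm}$, it is enough to show that $h$ fails the test of Lemma~\ref{climb} at a given place with probability much less than $e^{-Cm}$.

For this we need long paths in $\R^{n-1}$ on which $h(\cdot,t)$ is at least a positive multiple of $\log(1/t)$. We find them on a plane in $\R^3$ that has been crumpled at all scales. On any \emph{fixed} crumpled plane, planar topology and the symmetry $h\mapsto-h$ give paths on which $h\geq-\eps\log(1/t)$. By choosing the direction of each fold according to the field, we then raise $h$ on the whole surface by a definite multiple of $\log(1/t)$. The folds need a third boundary dimension, which is why $n\geq4$.

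\subsection{Earlier work}
Besides the results above, higher finiteness properties of kernels in RFRS groups are obtained in \cite{Fisher}, and explicit fibered or algebraically fibered manifolds in \cite{IMM5,IMM8,Guo}. Lemma~\ref{climb} is a geometric form of the criterion of Bieri, Neumann, Strebel and Renz \cite{BNS,BR}; it plays the part that Fried's theorem plays in \cite{DR}. Equidistribution of Hecke translates by way of a spectral gap is classical \cite{COU}, and Gaussian limits of eigenfunctions in towers of covers are studied in \cite{ABL}.

On the probabilistic side, the thick points of the log-correlated field are totally disconnected in the plane \cite{APP} and contain paths in sufficiently high dimensions \cite{DGZ}. We need only a crossing estimate at one scale at a time, but we need it in $\R^3$, and we prove it from scratch. The principle that an extra dimension strictly improves on planar self-duality is familiar from \cite{AG,DRRV}.

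\subsection{Moral}
In dimension at least $4$, algebraic fibering of a congruence manifold needs no cube complex: one harmonic form and the Hecke operators suffice. We do not prove Conjecture~\ref{conj}, and the argument says nothing about $n=3$ or about non-congruence covers of trialitarian manifolds. The next step would be:

\begin{question}
For $n\geq6$, do the rational classes near $\omega_m$ have finitely presented kernel with probability tending to $1$?
\end{question}

\subsection{Paper outline}
Section~\ref{s:geom} proves Lemma~\ref{climb}. Section~\ref{s:field} introduces $h$, and Section~\ref{s:hecke} compares it with $\omega_m$. Sections~\ref{s:fixed} and~\ref{s:choose} treat fixed and chosen crumpled planes respectively, and Section~\ref{s:main} proves the theorems. Throughout, balls are closed, and $C,c$ denote positive constants which may change from line to line and may depend on $\Gamma$, $\omega$ and parameters already fixed.

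\section{The geometric lemma}\label{s:geom}

\begin{proof}[Proof of Lemma~\ref{climb}]
Choose height functions for a basis of $H^1(\Lambda;\R)$. They are Lipschitz by cocompactness. Hence every rational $\chi'$ close enough to $\chi$ has a height function $F'$ such that $F'-F$ oscillates by at most $\tau$ on each ball of radius $L$. Then $f=\pm F'$ satisfies (1) with $3\tau$ in place of $4\tau$, and (2) with $2\tau$ in place of $\tau$. In particular $F'$ is unbounded, so $\chi'\neq0$; likewise $\chi\neq0$.

Fix the sign and a choice $x\mapsto x^+$. Suppose $x$ and $y$ are joined by a path on which $f\geq t$. Take points $x=x_0,\dots,x_l=y$ on the path with consecutive distances at most $R$. Then $x_i^+$ and $x_{i+1}^+$ are at most $3R$ apart, and $f\geq t+3\tau$ at both. So $x^+$ and $y^+$ are joined by a path on which $f\geq t+\tau$. Repeating this, for any $x$ and $y$ some iterates $x^{+\cdots+}$ and $y^{+\cdots+}$ are joined in $\{f\geq0\}$. If $f(x)\geq0$, the broken geodesic through $x,x^+,x^{++},\dots$ lies in $\{f>-D\}$, where $D=1+R\,\mathrm{Lip}(F')$.

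Thus $\{F'\geq0\}$ lies in a single component $U$ of $\{F'>-D\}$, and $\{F'\leq0\}$ lies in a single component $V$ of $\{F'<D\}$. Since $U\cup V=\Hn$ is simply connected, Mayer--Vietoris shows that $U\cap V$ is connected. This set is invariant under $\ker\chi'$. It lies in $\{|F'|\leq D\}$, on which $\ker\chi'$ acts cocompactly because $\chi'$ has cyclic image. So an orbit of $\ker\chi'$ in $U\cap V$ is coarsely connected, and $\ker\chi'$ is finitely generated.
\end{proof}

\section{The limiting Gaussian field}\label{s:field}

\subsection{Two Gaussian estimates}
We use the following standard facts about a continuous centered Gaussian field $Z$ on a compact set; see \cite{LT}.
\begin{enumerate}
\item[(G1)] Suppose $\Var Z(x)\leq v$ for all $x$. If $X$ is a function of $Z$ which is $1$-Lipschitz for the sup norm, and $\Prob(X>\mu)\leq1/2$, then $\Prob(X>\mu+t)\leq e^{-t^2/2v}$ for $t\geq0$.
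\item[(G2)] If $Z$ lives on a Euclidean or hyperbolic unit ball and $\Var(Z(x)-Z(y))\leq C\dist(x,y)$, then its oscillation exceeds $t$ with probability at most $Ce^{-ct^2}$.
\end{enumerate}
The first is Gaussian isoperimetry, and the second follows from it and Dudley's entropy bound.

\subsection{The field $h$}
Put $d=n-1\geq3$ and identify $\Hn$ with $\R^d\times(0,\infty)$. Let $W$ be white noise for the hyperbolic volume $s^{-d-1}dy\,ds$. Fix a smooth radial function $\kappa\geq0$ supported in the unit ball of $\R^d$, with $\int\kappa^2=1$. Let $h$ be the continuous version of
\[
h(x,t)=\int\Big(1_{s>t}\,\kappa\big(\tfrac{x-y}s\big)-1_{s>1}\,\kappa\big(\tfrac ys\big)\Big)\,dW(y,s).
\]
Only differences of values of $h$ matter, and their law is invariant under similarities of $\R^d$. Directly from the definition,
\begin{gather*}
\Var\big(h(x,t)-h(x,t')\big)=|\log(t/t')|,\\
\Var\big(h(x,t)-h(x',t)\big)\leq C\int_t^\infty\min\Big(1,\frac{|x-x'|^2}{s^2}\Big)\frac{ds}s.
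\end{gather*}
Hence $\Var(h(p)-h(q))\leq C\dist(p,q)$ for all $p,q$. A ball of radius $\rho\geq1$ is covered by $e^{C\rho}$ unit balls, so (G2) gives
\begin{equation}
\Prob\Big(\sup_{B(p,\rho)}|h-h(p)|>t\Big)\leq\exp(C\rho-ct^2/\rho).\tag{G3}
\end{equation}

\subsection{A harmonic version of $h$}
The link with automorphic forms is a uniqueness statement.

\begin{lemma}\label{unique}
Let $Z$ be a nonconstant harmonic map from $\Hn$ to a real Hilbert space, with $\|Z(p)-Z(q)\|^2=\Psi(\dist(p,q))$. Then $\Psi$ is determined by $n$ up to a positive factor.
\end{lemma}

\begin{proof}
The Laplacian of $q\mapsto\|Z(q)-Z(p)\|^2$ is $2\|\nabla Z(q)\|^2$, which equals the positive constant $n\Psi''(0)$. By the maximum principle, a smooth radial function vanishing at the center is determined by its Laplacian.
\end{proof}

For $p=(x,t)$ let $P_p(z)=c_d\,t^d(t^2+|z-x|^2)^{-d}$ be the Poisson kernel of $\Hn$. It is a probability density in $z$ and is harmonic in $p$. Set
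\[
H(p)=\int\Big(\int\kappa\big(\tfrac{z-y}s\big)P_p(z)\,dz-1_{s>1}\,\kappa\big(\tfrac ys\big)\Big)\,dW(y,s).
\]

\begin{lemma}\label{harmonic}
The variance of $H(p)-h(p)$ is a finite constant. As a map to the space of square-integrable random variables, $H$ satisfies the hypotheses of Lemma~\ref{unique}.
\end{lemma}

\begin{proof}
For the first claim we may take $p=(0,1)$, by similarity invariance. By Plancherel, the variance is a constant times
\[
\int_0^\infty\!\!\int_{\R^d}s^{d-1}|\hat\kappa(s\xi)|^2\,|\hat P_p(\xi)-1_{s>1}|^2\,d\xi\,ds.
\]
The part with $s<1$ is finite since $P_p\in L^2$. As $P_p$ has a first moment, $|\hat P_p(\xi)-1|\leq C|\xi|$, so the rest is at most $C\int_1^\infty s^{-3}ds$.

In particular $H$ is well defined and locally bounded. It inherits the mean value property from $P_p$, so it is harmonic. Let $\nu=(P_p-P_q)\,dz$, a signed measure of total mass zero. Since $\kappa$ is radial, Plancherel gives
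\[
\Var\big(H(p)-H(q)\big)=c\int|\hat\nu(\xi)|^2|\xi|^{-d}d\xi=-c'\iint\log|z-z'|\,d\nu(z)\,d\nu(z').
\]
This is positive for $p\neq q$. A M\"obius map $g$ carries $P_p\,dz$ to $P_{gp}\,dz$ and satisfies $|gz-gz'|^2=|g'(z)|\,|g'(z')|\,|z-z'|^2$. As $\nu$ has mass zero, the last integral is unchanged when $(p,q)$ is replaced by $(gp,gq)$. So it depends only on $\dist(p,q)$.
\end{proof}

From now on, $\Psi$ denotes the function with $\Var(H(p)-H(q))=\Psi(\dist(p,q))$.

\section{Random sums of Hecke translates}\label{s:hecke}

\subsection{Congruence lattices}
An arithmetic lattice in $\Isom^+(\Hn)$ with $n\geq4$ arises from a simply connected, absolutely almost simple group $\G$ over a totally real field $k$. This group is $G=\Spin(n,1)$ at one real place and is compact at the others. The lattice is a \emph{congruence lattice} if it contains the image of $\Delta=\G(k)\cap U$ for some compact open subgroup $U$ of the finite ad\`elic points of $\G$. Our set $A$ will lie in $\G(k)$, so Theorem~\ref{random} also holds if congruence subgroups are defined by way of the adjoint or special orthogonal group.

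Fix $\Gamma$ and $\omega$ as in Theorem~\ref{random}, and fix such a $\Delta$ with $U=\prod_vU_v$.

\subsection{The Hecke operator}
Choose a finite place $v$ at which $\G$ splits. Then $G_v=\G(k_v)$ has rank at least $2$, so it has property (T) \cite{BHV}. Let $\Delta'$ be the group of elements of $\G(k)$ lying in $U_w$ at all finite places $w\neq v$. It is a cocompact lattice in $G\times G_v$, and by strong approximation \cite{PR} it projects densely to each factor. Therefore
\[
\Delta\backslash G=\Delta'\backslash(G\times G_v)/U_v,
\]
and $G_v$ acts ergodically on $\Delta'\backslash(G\times G_v)$.

Let $\Omega\supset U_v$ be a compact, symmetric, $U_v$-bi-invariant generating set of $G_v$. By property (T), averaging over $\Omega$ has norm $\lambda<1$ on the $L^2$ functions of mean zero. Write $\Omega=\bigsqcup_{g\in A}g^{-1}U_v$ with $A\subset\Delta'$. On $\Delta\backslash G$ this average is the Hecke operator
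\[
T\varphi(\beta)=|A|^{-1}\sum_{g\in A}\varphi(g\beta).
\]
This is the set $A$ of Theorem~\ref{random}.

Fix a faithful linear representation of $\G$. For $g\in A^m$, the entries of $g^{\pm1}$ have $v$-adic valuation at least $-Cm$. So every $g\in A^m$ conjugates the principal congruence subgroup of $\Delta$ of level $v^{C'm}$ into $\Delta$, for a suitable integer $C'$. Thus $\Gamma_m$ is a congruence lattice and $[\Gamma:\Gamma_m]\leq e^{Cm}$.

\subsection{Comparison with $h$}
Let $u$ be a harmonic height function for $\omega$, that is, a primitive of its harmonic representative. The map sending $p\in\Hn$ to the function $\beta\mapsto u(\beta p)-u(\beta o)$, where $o$ is a basepoint, takes values in $L^2(\Delta\backslash G)$ and satisfies the hypotheses of Lemma~\ref{unique}. After rescaling $\omega$, we may therefore assume that
\[
\int_{\Delta\backslash G}\big(u(\beta p)-u(\beta q)\big)^2d\beta=\Psi(\dist(p,q)),
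\]
where $d\beta$ is the invariant probability measure. The Gaussian field
\[
F_m=|A|^{-m/2}\sum_{g\in A^m}\xi_g\,u\circ g
\]
is a height function for a positive multiple of $\omega_m$. Since $du$ is bounded, (G2) applies to $F_m$ on every unit ball, uniformly in $m$.

\begin{lemma}\label{cov}
For all $p,q\in\Hn$, with $\rho=\dist(p,q)$, we have
\[
\big|\Var(F_m(p)-F_m(q))-\Psi(\rho)\big|\leq Ce^{2\rho-cm}.
\]
\end{lemma}

\begin{proof}
Take $o'$ at distance $\rho$ from $o$, and put $\varphi(\beta)=(u(\beta o)-u(\beta o'))^2-\Psi(\rho)$. This is a function of mean zero on $\Delta\backslash G$. If $(p,q)=(\beta o,\beta o')$, the quantity to be bounded is $|T^m\varphi(\beta)|$.

Give $G$ a left-invariant Riemannian metric. Both the sup norm and the Lipschitz constant of $\varphi$ are at most $\ell=Ce^{2\rho}$. The same holds for $T^m\varphi$, which is an average of left translates, and $\|T^m\varphi\|_2\leq\lambda^m\ell$. If $|T^m\varphi|=\theta\ell$ at some point, then $|T^m\varphi|\geq\theta\ell/2$ on a ball of radius $\theta/2$. Since $\Delta\backslash G$ is compact and $\theta\leq1$, this gives $c\,\theta^{2+\dim G}\leq\lambda^{2m}$. Hence $\theta\leq Ce^{-cm}$.
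\end{proof}

\begin{proposition}\label{couple}
There is $c_0>0$ with the following property. Let $m$ be large and $L=c_0m$. For any upper half-space coordinates on $\Hn$ and any point $a$, the fields $F_m$ and $h$ can be realized on one probability space so that, for all $t>0$,
\[
\Prob\Big(\sup_{B(a,L)}\big|(F_m-F_m(a))-(h-h(a))\big|>t\Big)\leq\exp(CL-ct^2).
\]
\end{proposition}

\begin{proof}
Choose a $1$-dense subset $\mathcal Y$ of $B(a,L)$ with at most $e^{CL}$ points. Let $\Sigma$ and $\Sigma'$ be the covariance matrices of $(F_m(p)-F_m(a))_{p\in\mathcal Y}$ and $(H(p)-H(a))_{p\in\mathcal Y}$. By Lemma~\ref{cov} and polarization, their entries differ by at most $Ce^{4L-cm}$. So for small $c_0$ the operator norm of $\Sigma-\Sigma'$ is at most $1$, and hence
\[
\|\Sigma^{1/2}-\Sigma'^{1/2}\|\leq\|\Sigma-\Sigma'\|^{1/2}\leq1.
\]
Realize the two vectors as $\Sigma^{1/2}Z$ and $\Sigma'^{1/2}Z$ for a single standard Gaussian vector $Z$. Corresponding coordinates then differ by Gaussians of variance at most $1$. Sample $F_m$ and $W$ from their conditional laws given these vectors.

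Now use Lemma~\ref{harmonic} to replace $H$ by $h$ on $\mathcal Y\cup\{a\}$, and apply (G2) to $F_m$ and $h$ on the unit balls about the points of $\mathcal Y$. A union bound finishes the proof.
\end{proof}

\section{Crossings on a fixed crumpled plane}\label{s:fixed}

\subsection{Crumpled planes}
We work in $\R^2\subset\R^3\subset\R^d$. Let $\delta$ be the reciprocal of a sufficiently large integer, and let $N=\delta^{-82}$. Fix a smooth $\psi\colon\R^3\to[0,1]$ which is supported in $(-1,1)^3$ and equals $1$ on $[-\frac34,\frac34]^3$. List as $(P_i,\mathbf v_i)$, for $1\leq i\leq81$, all pairs consisting of a coset of $3\Z^3$ in $\Z^3$ and a standard basis vector of $\R^3$.

We deform $\R^2$ in \emph{stages} $j=0,1,2,\dots$, each made of \emph{steps} $i=1,\dots,81$. Step $i$ of stage $j$ has \emph{amplitude} $\alpha=\delta^iN^{-j}$ and its own signs $\sigma_p=\pm1$, indexed by $p\in P_i$. It applies the diffeomorphism
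\[
\Theta(x)=x+\alpha\sum_{p\in P_i}\sigma_p\,\psi(N^jx-p)\,\mathbf v_i .
\]
This map preserves each cube $N^{-j}(p+(-1,1)^3)$ with $p\in P_i$, and is the identity elsewhere. The amplitudes of all later steps add up to at most $2\delta\alpha$. Let $\Phi_j\colon\R^2\to\R^3$ be the result of the stages before $j$, and let $\Phi=\Phi_\infty$ be their uniform limit.

\begin{lemma}\label{flat}
For small $\delta$ the following hold for all choices of signs, with $C$ independent of $\delta$.
\begin{enumerate}
\item Each stage is $2$-bi-Lipschitz and turns tangent planes by a total angle of at most $C\delta$. Also $|\Phi_l-\Phi_j|\leq2\delta N^{-j}$ for $j\leq l\leq\infty$.
\item If $S$ is the surface before or after any step of stage $j$, then $\dist(y-x,T_xS)\leq C\delta N^j|y-x|^2$ for all $x,y\in S$.
\item In the normal cylinder of radius and half-height $20N^{-j}$ centered at any of its points, $\Phi_j(\R^2)$ is a graph of slope at most $1/10$ over a disc in the tangent plane.
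\end{enumerate}
\end{lemma}

\begin{proof}
In stage $j$ we have $\|D\Theta-I\|\leq C\delta$ and $\|D^2\Theta\|\leq C\delta N^j$. This gives (1). By Taylor's formula, if the inequality in (2) holds with coefficient $\mu$ before a step, it holds with coefficient $(1+C\delta)\mu+C\delta N^j$ after it. So a whole stage increases $\mu$ to at most $2\mu+C\delta N^j$. Initially $\mu=0$, and (2) follows by induction.

By (2), the second fundamental form of the complete surface $\Phi_j(\R^2)$ is at most $C\delta N^j$. So the sheet through the given point is a graph as in (3). Any other point of the surface in the cylinder would lie directly above or below a point $x$ of this sheet, contradicting (2) at $x$.
\end{proof}

\subsection{Bands of scales}
For integers $j,r\geq0$ put
\[
h_{j,r}(x)=h(x,N^{-j-r})-h(x,N^{-j}).
\]
This has variance $r\log N$ and depends only on the noise in $B(x,N^{-j})\times[N^{-j-r},N^{-j}]$. For $K\leq r$ we have $h_{j,r}=h_{j,K}+h_{j+K,r-K}$. The difference $h_{j,r}(x)-h_{j,r}(y)$ has variance at most $C(N^{j+r}|x-y|)^2$. If $|x-y|\geq\theta N^{-j}$ with $\theta<1$, the two values have covariance at most $\log(2/\theta)$.

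A \emph{brick} is an axis-parallel rectangle in $\R^2$ with sides $60$ and $20$. A \emph{long crossing} is a path in the brick joining its two short sides.

\begin{proposition}\label{fixed}
For every $\eps>0$ there are $C,c>0$ such that, for every deterministic choice of signs, every brick and every $r\geq1$, the following holds with probability at least $1-Ce^{-cr}$: the brick has a long crossing on which $h_{0,r}\circ\Phi>-3\eps r$.
\end{proposition}

We prove this by ruling out the paths that could block such a crossing. For $w\in\R^2$, a \emph{$(w,j)$-arm} is a path $\gamma$ in $\R^2$ such that $\Phi_j\circ\gamma$ starts in $B(\Phi_j(w),N^{-j})$, stays in $B(\Phi_j(w),10N^{-j})$, and ends on the boundary of the larger ball. Set
\[
X(w,j,r)=\sup_\gamma\,\min_\gamma\,h_{j,r}\circ\Phi,
\]
the supremum being over all $(w,j)$-arms.

\begin{lemma}\label{arms}
For every $\eps>0$ there is $t_0$ such that $\Prob(X(w,j,r)>\eps r+t_0)\leq1/2$ for all $w,j,r$ and all deterministic signs.
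\end{lemma}

\begin{proof}
Choose an integer $J\geq3$ with
\[
\frac{\eps^2(J-1)}{8\log N}>3\log(2N).
\]
Let $K$ be large in terms of $J$ and $\eps$. Put $D=8(2N)^K$ and $q=1/(16J^3D)$. Finally let $t_0$ be large in terms of all of these. We show by induction on $r$ that the probability in question is at most $q$.

We always have $X(w,j,r)\leq\max_{B(\Phi_j(w),11N^{-j})}h_{j,r}$, and the law of this maximum does not depend on $w$ or $j$. This settles the cases $r<K$, once $t_0$ is large. So let $r\geq K$.

\emph{Types of crossings.} Use the chart of Lemma~\ref{flat}(3) at $\Phi_j(w)$, with lengths measured in units of $N^{-j}$. An arm starts in $[-1,1]^2$ and leaves $[-2,2]^2$. So it has a subpath in one of the four rotates of $[1,2]\times[-2,2]$ which joins the two long sides and meets them only at its ends. Consider the rectangle $[1,2]\times[-2,2]$, and call all such left-to-right paths in it \emph{crossings}.

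Draw the $J$ vertical transversals with abscissae $1+i/(J+1)$, for $1\leq i\leq J$. Cut each into $D$ equal closed segments, numbered upwards. By Lemma~\ref{flat}, the image of each segment under $\Phi_{j+K}$ has diameter at most $N^{-j-K}$. The \emph{type} of a crossing is the vector $\mathbf t\in\{1,\dots,D\}^J$ whose $i$th entry is the lowest segment it meets on the $i$th transversal.

Disjoint crossings have types that are comparable in the coordinatewise order. Indeed, suppose $\gamma$ starts below $\gamma'$, but that on some transversal we meet $\gamma'$ first when going up. Go up that transversal from the bottom to $\gamma'$, back along $\gamma'$, and then up the left side. This path joins the bottom to the top and misses $\gamma$, which is impossible.

For each type that occurs, let $X_{\mathbf t}$ be the supremum of $\min_\gamma h_{j,r}\circ\Phi$ over crossings $\gamma$ of that type. Call $\mathbf t$ \emph{heavy} if $\Prob(X_{\mathbf t}>0)>1/2$, and \emph{light} otherwise. Suppose $\mathbf t$ and $\mathbf t'$ are heavy. Since $-h$ has the same law as $h$, with positive probability $h_{j,r}\circ\Phi$ is positive on a crossing of type $\mathbf t$ and negative on one of type $\mathbf t'$. These crossings are disjoint. So the heavy types form a chain, and there are at most $JD$ of them.

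\emph{Light types.} For these, (G1) gives
\[
\Prob(X_{\mathbf t}>\eps r+t_0)\leq\exp\Big(-\frac{(\eps r+t_0)^2}{2r\log N}\Big)\leq\exp\Big(-\frac{2\eps t_0}{\log N}\Big).
\]

\emph{Heavy types.} Fix one, pick a point $w_i\in\R^2$ in each of its $J$ segments, and put $z_i=\Phi_{j+K}(w_i)$. Choose $l=l(J)$ with $2^{-l}/(J+1)\geq8\delta N^{-l}$; we may assume $K\geq l$. Apply the bi-Lipschitz bound of Lemma~\ref{flat}(1) for $l$ stages and the displacement bound after that. This shows that the $z_i$ are at least $\theta N^{-j}$ apart, where $\theta=2^{-l-1}/(J+1)$ does not depend on $K$. We may assume $\theta>30N^{-K}$.

Every crossing of type $\mathbf t$ therefore contains, up to orientation, a $(w_i,j+K)$-arm for each $i$. So $X_{\mathbf t}\leq X_i+Y_i$ for each $i$, where
\[
X_i=X(w_i,j+K,r-K),\qquad Y_i=\max_{B(z_i,11N^{-j-K})}h_{j,K}.
\]
If $X_{\mathbf t}>\eps r+t_0$, then either two of the $X_i$ exceed $\eps(r-K)+t_0$, or $J-1$ of the $Y_i$ exceed $\eps K$. The $X_i$ depend on disjoint parts of the noise. By induction, the first alternative has probability at most $J^2q^2$.

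For the second, (G2) shows after rescaling that $Y_i-h_{j,K}(z_i)$ exceeds $\eps K/2$ with probability at most $Ce^{-c\eps^2K^2}$, where $C,c$ do not depend on $K$. The average of any $J-1$ of the values $h_{j,K}(z_i)$ has variance at most $K\log N/(J-1)+\log(2/\theta)$. So the second alternative has probability at most
\[
CJe^{-c\eps^2K^2}+J\exp\Big(-\frac{\eps^2K^2/8}{K\log N/(J-1)+\log(2/\theta)}\Big).
\]
By the choice of $J$, this is less than $D^{-3}$ for large $K$.

\emph{Conclusion.} Summing over the four rectangles and all types,
\[
\Prob\big(X(w,j,r)>\eps r+t_0\big)\leq4J^3Dq^2+4JD^{-2}+4D^Je^{-2\eps t_0/\log N}.
\]
The first term equals $q/4$. The second is at most $q/4$ for large $K$, and the third is at most $q/2$ for large $t_0$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{fixed}]
By Lemma~\ref{arms} and (G1), we have $\Prob(X(w,0,r)>2\eps r)\leq Ce^{-cr}$. The brick is covered by the open sets where $h_{0,r}\circ\Phi>-3\eps r$ and where $h_{0,r}\circ\Phi<-2\eps r$. If the first contains no long crossing, then by the Hex theorem the second contains a path joining the long sides. That path contains a $(w,0)$-arm for one of $61$ equally spaced points $w$ on a long side. Now apply the bound above to $-h$.
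\end{proof}

\section{Choosing the crumpled plane}\label{s:choose}

We now let the signs depend on the field.

\begin{theorem}\label{gain}
There are $\eta,C,c>0$ and a random choice of the signs such that, for every brick and every $r\geq1$, the following holds with probability at least $1-Ce^{-cr}$: the brick has a long crossing on which $h_{0,r}\circ\Phi>\eta r$.
\end{theorem}

\subsection{The choice of signs}
Consider step $i$ of stage $j$, with amplitude $\alpha$, and suppose all earlier signs have been chosen. Assign to this step the \emph{layer} $\R^d\times[\alpha/40,\alpha/20]$. Layers of different steps are disjoint, and those of stage $j$ lie between the heights $N^{-j-1}$ and $N^{-j}$.

Let $S$ be the current surface. Let $S^+$ and $S^-$ be the surfaces obtained from it by taking all signs of this step to be $+1$, respectively $-1$. Let $V^\pm$ be the open $\alpha/10$-neighborhood of $S^\pm$ in $\R^d$. For $p\in P_i$ put
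\begin{gather*}
Q_p=N^{-j}\big(p+[-\tfrac32,\tfrac32)^3\big)\times\R^{d-3},\\
f_p(y,s)=\big(1_{V^+}(y)-1_{V^-}(y)\big)\,1_{Q_p}(y)\,1_{[\alpha/40,\alpha/20]}(s).
\end{gather*}
The $f_p$ have disjoint supports. These supports have bounded hyperbolic volume, so $\|f_p\|_2\leq C$, where $C$ depends only on $N$ and $d$. Put $e_p=f_p/\|f_p\|_2$ and $\xi_p=\int e_p\,dW$. If $\|f_p\|_2=0$, put $e_p=0$ and let $\xi_p$ be a new independent standard Gaussian. We choose
\[
\sigma_p=\operatorname{sign}\xi_p .
\]

\subsection{Removing the dependence}
Let $\phi$ be the standard normal distribution function, and define
\[
\zeta_p=|\xi_p|-\phi^{-1}\big(2\phi(|\xi_p|)-1\big).
\]
This is positive, since $2\phi-1<\phi$. Define a new noise $W'$ by subtracting $\sum_p\sigma_p\zeta_pe_p$ from $W$ in each layer, and leaving $W$ unchanged outside the layers.

\begin{lemma}\label{noise}
The noise $W'$ is a white noise independent of all the signs. The variables $\zeta_p$, taken over all steps and all $p$, are independent and identically distributed.
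\end{lemma}

\begin{proof}
Condition on everything used before a given step. The nonzero $e_p$ are then a fixed orthonormal family. So the $\xi_p$ are independent standard Gaussians, independent of the part of the layer's noise orthogonal to the $e_p$. Passing to $W'$ leaves that part alone and replaces $\xi_p$ by
\[
\xi_p'=\sigma_p\,\phi^{-1}\big(2\phi(|\xi_p|)-1\big).
\]
Here $2\phi(|\xi_p|)-1$ is uniform on $(0,1)$ and independent of $\sigma_p$. Hence $\xi'_p$ is a standard Gaussian independent of $\sigma_p$.

Thus, given the past, the new layer is a white noise independent of the fair signs $\sigma_p$. This conditional law does not depend on the past, and neither does that of the $\zeta_p$. The noise outside the layers is never used. Both claims follow.
\end{proof}

Let $h'$ be the field built from $W'$. For $x\in\R^3$ let $p_j(x)\in\Z^3$ be obtained by rounding the coordinates of $N^jx$ to the nearest integer, with halves rounded up. Each $p\in\Z^3$ occurs in three steps of stage $j$; let $\zeta_{j,p}$ be the least of the three corresponding values $\zeta_p$.

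\begin{lemma}\label{positive}
There is $c_1>0$ such that, for all $x\in\Phi(\R^2)$ and all $r$,
\[
h_{0,r}(x)\geq h'_{0,r}(x)+c_1\sum_{j<r}\zeta_{j,p_j(x)}.
\]
\end{lemma}

\begin{proof}
The difference $h_{0,r}(x)-h'_{0,r}(x)$ is the sum, over all steps of the stages $j<r$ and all $p$, of the terms
\[
\zeta_p\int\sigma_pe_p(y,s)\,\kappa\big(\tfrac{x-y}s\big)\,s^{-d-1}dy\,ds.
\]
Only finitely many of these are nonzero. We show that each is nonnegative, and that each stage $j$ supplies one which is at least $c_1\zeta_{j,p_j(x)}$.

Write $x=\Phi(w)$. For a given step, let $x_0\in S$ and $x_1$ be the positions of $w$ just before and just after it, so that $|x-x_1|\leq2\delta\alpha$. Suppose the integrand is nonzero at $(y,s)$. Then $y\in Q_p$ and $|y-x|\leq\alpha/20$, so $|y-x_1|<\alpha/10$ and $x_1\in N^{-j}(p+(-2,2)^3)$. In this cube the new surface coincides with $S^{\sigma_p}$. Hence $y\in V^{\sigma_p}$, and $\sigma_pf_p(y,s)\geq0$.

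Now fix $j$ and take $p=p_j(x)$. Some standard basis vector $\mathbf v$ has a component of size at least $1/\sqrt3$ normal to $\Phi_j(\R^2)$ at $\Phi_j(w)$. Consider the step of stage $j$ given by $\mathbf v$ and the coset of $p$. By Lemma~\ref{flat}(1), the component of $\mathbf v$ normal to $S$ at $x_0$ has size at least $1/2$. Moreover $\psi(N^j\,\cdot-p)=1$ on $B(x_0,3\alpha)$.

It follows that $x_1=x_0+\sigma_p\alpha\mathbf v$, and that any point of $S^{-\sigma_p}$ within $\alpha$ of $x_1$ has the form $z-\sigma_p\alpha\mathbf v$ with $z\in S\cap B(x_0,3\alpha)$. The difference of these two points is $2\sigma_p\alpha\mathbf v-(z-x_0)$. By Lemma~\ref{flat}(2), its normal component has size at least $\alpha-9C\delta N^j\alpha^2\geq\alpha/2$.

So $\dist(x_1,S^{-\sigma_p})\geq\alpha/2$. The ball $B(x,\alpha/20)$ of $\R^d$ therefore misses $V^{-\sigma_p}$, and it lies in $V^{\sigma_p}\cap Q_p$. Thus $\sigma_pf_p=1$ on the part of the layer where the kernel is nonzero. The corresponding term equals $\zeta_p\|f_p\|_2^{-1}(\log2)\int\kappa$, which is at least $c_1\zeta_p$.
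\end{proof}

\begin{proof}[Proof of Theorem~\ref{gain}]
Choose $\zeta_0>0$ so small that $q_0=\Prob(\zeta_{j,p}<\zeta_0)$ satisfies $2\sqrt{q_0}\,N^3\leq e^{-1}$. The image of the brick under $\Phi$ lies in a fixed cube of side $100$. On that cube the sequence $(p_j(x))_{j<r}$ takes at most $CN^{3r}$ values. For each value, the probability that at least $r/2$ of the $\zeta_{j,p_j}$ are less than $\zeta_0$ is at most $2^rq_0^{r/2}$. Put $\eta=c_1\zeta_0/4$. By Lemma~\ref{positive}, with probability at least $1-Ce^{-r}$ we have
\[
h_{0,r}\circ\Phi\geq h'_{0,r}\circ\Phi+2\eta r
\]
on the whole brick. By Lemma~\ref{noise}, we may condition on the signs and apply Proposition~\ref{fixed} to $h'$, with $\eps=\eta/3$. The two estimates together prove the theorem.
\end{proof}

\section{Proof of the main result}\label{s:main}

\subsection{The local test for $h$}
The failure probability in Theorem~\ref{gain} is only exponentially small, which is not enough to beat the volume of the cover. We improve it by making many independent attempts. Put $\eps=\eta/(800\log N)$.

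\begin{proposition}\label{local}
Let $R$ be large and $L=R^{3/2}$. Let $a,b$ be points of the upper half-space at the same height, with $\dist(a,b)\leq4R$. With probability at least $1-\exp(-R^{7/4})$, both of the following hold:
\begin{enumerate}
\item Some $a^+\in B(a,R/2)$ has $h(a^+)\geq h(a)+100\eps R$.
\item Some path from $a$ to $b$ in $B(a,L/2)$ has $h\geq\min(h(a),h(b))-\eps R$ throughout.
\end{enumerate}
\end{proposition}

\begin{proof}
After a similarity, $a=(0,R^2)$ and $b=(x_b,R^2)$, where $x_b$ lies on the first coordinate axis and $|x_b|\leq e^{3R}$. Let $I$ be the segment from $0$ to $x_b$. Let $r_0$ be a large constant, and put
\[
r_1=\lfloor R/(4\log N)\rfloor,\qquad r_2=\lfloor L/(4\log N)\rfloor.
\]
We say that $(x,N^{-r})$ has \emph{level} $r$. Call such a point \emph{good} if $x\in\R^2\times[-1,1]$, if $h_{0,r}(x)>\eta r$, and if one of the following holds:
\begin{itemize}
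\item $r_0\leq r\leq r_2$ and $x$ is within $50$ of an end of $I$;
\item $r=r_2$ and $x$ is within $50$ of $I$.
\end{itemize}
Let $E$ be the event that there is a path with the following description. It consists of horizontal arcs of good points, joined by vertical segments of hyperbolic length $\log N$. It begins at level $r_0$ over $B(0,50)$, visits level $r_1$ over $B(0,50)$, and ends at level $r_0$ over $B(x_b,50)$.

We claim that $\Prob(E)\geq1/2$. For each $r\in[r_0,r_2]$ and each end of $I$, take the brick centered there, parallel to $I$ if $r_2-r$ is even and perpendicular to it otherwise. (If $x_b=0$, use the first axis as the direction of $I$.) For $r=r_2$, connect the two bricks by a chain of at most $Ce^{3R}$ bricks centered on $I$, alternately parallel and perpendicular, with consecutive centers at most $20$ apart. By Theorem~\ref{gain}, all of these bricks have long crossings with $h_{0,r}\circ\Phi>\eta r$, except with probability at most
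\[
\sum_{r\geq r_0}Ce^{-cr}+Ce^{3R-cr_2}\leq1/2.
\]
Lift each crossing to $\Hn$ by $w\mapsto(\Phi(w),N^{-r})$. The lifts consist of good points. Crossings of consecutive bricks intersect in $\R^2$, so their lifts either meet or are joined by a vertical segment of length $\log N$. This proves the claim.

The event $E$ depends only on the noise in $\{s\leq1,\ |y_3|\leq2\}$. Its translates by $5i$ in the third coordinate, for integers $0\leq i<R^2$, are therefore independent. At least one of them occurs, except with probability at most $2^{-R^2}$.

For a good point $(x,N^{-r})$ of any of these translates, the point $(x,1)$ lies within $C\log R$ of $a$ or $b$ in the first case, and within $CR$ of $a$ in the second. The ends of the path are within $C\log R$ of $a$ and $b$ respectively. The whole path lies in $B(a,CR+L/4)\subset B(a,L/2)$. By (G3), except with probability at most $\exp(-cR^2/\log R)$, we have:
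\begin{enumerate}
\item[(i)] $|h-h(a)|\leq\eps R/2$ on $B(a,C\log R)$, and likewise for $b$;
\item[(ii)] $|h-h(a)|\leq\eta r_2$ on $B(a,CR)$;
\item[(iii)] $|h(p)-h(q)|\leq\eps R/2$ for all $p,q\in B(a,L)$ with $\dist(p,q)\leq\log N$.
\end{enumerate}
Here (ii) uses $r_2^2/R\geq cR^2$, and (iii) uses a union bound over $e^{CL}$ balls of bounded radius.

Since $h(x,N^{-r})=h(x,1)+h_{0,r}(x)$, conditions (i) and (ii) give $h\geq\min(h(a),h(b))-\eps R/2$ at all good points. By (iii), the vertical segments lose at most a further $\eps R/2$. Joining the ends of the path to $a$ and $b$ by geodesics, and using (i) again, proves (2). For (1), let $a^+$ be the point visited at level $r_1$. Then $\dist(a,a^+)\leq C\log R+R/4\leq R/2$, and
\[
h(a^+)-h(a)\geq\eta r_1-\eps R/2\geq100\eps R.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{random}}
The set $A$ and the bound on the index were given in Section~\ref{s:hecke}. Let $L=c_0m$ as in Proposition~\ref{couple}, and let $R=L^{2/3}$. Fix a $\Gamma$-invariant, locally finite, $1$-dense subset $\mathcal Y\subset\Hn$. The pairs $a,b\in\mathcal Y$ with $\dist(a,b)\leq4R$ fall into at most $e^{Cm}$ orbits under $\Gamma_m$.

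Any two points lie on a common horosphere, so for each pair we can choose coordinates in which $a$ and $b$ have the same height. Apply Proposition~\ref{couple} with $t=\eps R$, apply Proposition~\ref{local} to $h$ and to $-h$, and apply (G2) to $F_m$. Except with probability at most $3\exp(-R^{7/4})$, both $f=F_m$ and $f=-F_m$ satisfy the following:
\begin{itemize}
\item some $a^+\in B(a,R/2)$ has $f(a^+)\geq f(a)+99\eps R$;
\item some path from $a$ to $b$ in $B(a,L/2)$ has $f\geq\min(f(a),f(b))-3\eps R$;
\item $|f-f(a)|\leq\eps R$ on $B(a,1)$.
\end{itemize}
These statements involve only differences of values of $F_m$, so they depend only on the $\Gamma_m$-orbit of the pair. Since $R^{7/4}=(c_0m)^{7/6}$, they hold for all pairs at once, except with probability at most
\[
3e^{Cm}\exp\big(-(c_0m)^{7/6}\big)\leq\exp(-cm^{7/6}).
\]
Suppose they do. Given $x,y$ with $\dist(x,y)\leq3R$, join them by geodesics to points $a,b\in\mathcal Y$ at distance at most $1$. This shows that $F_m$ satisfies both hypotheses of Lemma~\ref{climb} with $\tau=4\eps R$. Hence $\omega_m$ is fibered.\qed

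\subsection{Proof of Theorem~\ref{main}}
Every non-trialitarian commensurability class of arithmetic lattices in $\Isom^+(\Hn)$, with $n\geq4$, contains a congruence lattice $\Gamma$ with $b_1(\Gamma)>0$. This is due to Millson \cite{Millson} for type I and to Li and Millson \cite{LM} for type II; see also \cite[Cor.~1.8]{BC13}. Positivity of $b_1$ passes to subgroups of finite index. So we may take $\Gamma$ to be torsion-free and commensurable with $\pi_1(M)$.

By Theorem~\ref{random}, some $\Gamma_m$ has a nonzero rational class with finitely generated kernel. Its restriction to the finite-index subgroup $\Gamma_m\cap\pi_1(M)$ again has infinite cyclic image and finitely generated kernel. This subgroup gives the required cover, and it is a congruence lattice whenever $\pi_1(M)$ is.\qed

\end{document}
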